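\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title[Rayleigh Polynomials and Negative Association]{Rayleigh Polynomials and Negative Association:\\ The Conjectures of Pemantle and Wagner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Pemantle and Wagner that every Rayleigh measure is negatively associated. The failure is not confined to a constant factor. For every $\eta>0$ we construct a Rayleigh measure with an element of probability less than $\eta$ that has probability greater than $1-\eta$ given an increasing event in the other elements.

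The same measures refute Pemantle's conjecture without external fields, and they show that the Rayleigh property does not imply negative regression. We also obtain a Rayleigh measure with an increasing event that is negatively correlated with every element.

The examples are perturbations of a mean-field polynomial built from blocks of three variables. The decisive sign is that of the discriminant of a quadratic polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the passage from pairwise negative correlation to negative correlation of arbitrary increasing events. The model case is the uniform spanning tree. By Kirchhoff's formula and Rayleigh's monotonicity law, any two edges $i\ne j$ of a connected graph satisfy
\[
 \mathbb P(i,j\in S)\le \mathbb P(i\in S)\,\mathbb P(j\in S),
\]
where $S$ is a random spanning tree with arbitrary positive edge weights. Feder and Mihail~\cite{FM} deduced from such inequalities that increasing events depending on disjoint sets of edges are negatively correlated.

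Their induction uses the fact that all spanning trees have the same size. Pemantle~\cite{Pem} and Wagner~\cite{Wag} conjectured that this hypothesis can be dropped. We show that it cannot.

Throughout, $E$ is a finite set and $\mu$ is a probability measure on the subsets $S$ of $E$. Its generating polynomial is $f(x)=\sum_S\mu(S)x^S$, where $x^S=\prod_{i\in S}x_i$. An \emph{external field} $x\in\R_{>0}^E$ replaces $\mu(S)$ by $\mu(S)x^S/f(x)$. An event is \emph{increasing} if it is closed under taking supersets. The measure $\mu$ is \emph{negatively associated} if $\mu(\cA\cap\mathcal B)\le\mu(\cA)\mu(\mathcal B)$ for all increasing events $\cA,\mathcal B$ that depend on disjoint sets of elements.

\subsection{The Rayleigh property and negative association}

\begin{definition}
A multiaffine polynomial $f$ with nonnegative coefficients is \emph{Rayleigh} if
\begin{equation}\label{eq:rayleigh}
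 \partial_if(x)\,\partial_jf(x)\ge f(x)\,\partial_i\partial_jf(x)
 \qquad\text{for all } i\ne j \text{ and } x\in\R_{>0}^E.
\end{equation}
A measure is Rayleigh if its generating polynomial is Rayleigh.
\end{definition}

Thus a measure is Rayleigh when every two elements are negatively correlated in every external field. The name comes from~\cite{CW}. The following conjecture is due to Pemantle~\cite{Pem}; in this form it is \cite[Conjecture~3.7]{Wag}.

\begin{conj}\label{conj:main}
Every Rayleigh measure is negatively associated.
\end{conj}

Conjecture~\ref{conj:main} is known for homogeneous measures~\cite{FM} (see also \cite[Theorem~3.8]{Wag}) and for exchangeable measures~\cite{Pem}. Borcea, Br\"and\'en and Liggett~\cite{BBL} proved it for measures with a real stable generating polynomial. Kahn and Neiman~\cite{KN} proved it for measures that are symmetric in all elements but one. The papers \cite{BBL,KN} also disprove several companion conjectures of Pemantle and Wagner, notably on the log-concavity of the law of $|S|$. They leave Conjecture~\ref{conj:main} open, and we know of no later resolution.

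Our main result disproves it, already when one of the two events is the presence of a single element.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there exist a finite set $E$, a Rayleigh measure $\mu$ that gives positive mass to every subset of $E$, an element $\star\in E$, and an increasing event $\cA$ not depending on $\star$, such that
\[
 \mu(\star\in S)<\eta
 \qquad\text{and}\qquad
 \mu(\star\in S\mid\cA)>1-\eta .
\]
\end{theorem}

In particular, there is no constant $C$ such that $\mu(\cA\cap\mathcal B)\le C\mu(\cA)\mu(\mathcal B)$ for all Rayleigh measures and all increasing events on disjoint sets of elements. The event $\cA$ is simple: $E\setminus\{\star\}$ is divided into triples, and $\cA$ says that $S$ meets every triple.

\subsection{Pemantle's hierarchy}

Pemantle~\cite{Pem} considered three properties of a measure.
\begin{itemize}
\item CNA: the measure is negatively associated, and remains so after conditioning on the states of any set of elements.
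\item JNRD (negative regression): given the states of any set of elements, the law of the remaining elements is stochastically decreasing in those states.
\item h-NLC: every marginal $\mu'$ satisfies $\mu'(S\cup T)\mu'(S\cap T)\le\mu'(S)\mu'(T)$.
\end{itemize}
Each property implies the next. The suffix $+$ means that a property holds in every external field. The property h-NLC$+$ is equivalent to the Rayleigh property; see \cite[Section~2]{BBL}. Pemantle proposed two statements.

\begin{conj}\label{conj:hierarchy}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The properties \textup{CNA$+$}, \textup{JNRD$+$} and \textup{h-NLC$+$} are equivalent.
\item The properties \textup{CNA}, \textup{JNRD} and \textup{h-NLC} are equivalent.
\end{enumerate}
\end{conj}

\begin{theorem}\label{thm:hierarchy}
There is a measure that satisfies \textup{h-NLC$+$} but is neither negatively associated nor \textup{JNRD}. Hence both parts of Conjecture~\ref{conj:hierarchy} are false.
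\end{theorem}

\subsection{The Feder--Mihail property}

The induction in~\cite{FM} needs, for each increasing event, one element that is nonnegatively correlated with it. Kahn and Neiman~\cite{KN} isolated this property and named it after Feder and Mihail. It is automatic for homogeneous measures, but it does not follow from the Rayleigh property.

\begin{theorem}\label{thm:FM}
There exist a Rayleigh measure on the subsets of a nonempty finite set and an increasing event that is strictly negatively correlated with every element.
\end{theorem}

Our approach resembles the work of Fradelizi, Hubard, Manui, Ndiaye, Wang and Zvavitch~\cite{FHMNWZ} on zonoids. They express a global inequality through the Rayleigh differences of a multiaffine polynomial \cite[Section~2]{FHMNWZ}. They then refute Courtade's conjecture in high dimensions by a perturbation whose leading terms cancel \cite[Section~4.2.2]{FHMNWZ}. The surviving coefficient is computed in a fixed small dimension and transferred to larger ones, and strict inequalities keep the perturbation admissible.

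Here the surviving coefficient comes from one triple. For a random variable $X$ with law $(q_1,q_2,q_3)$ on $\{1,2,3\}$,
\begin{equation}\label{eq:disc}
 \Var X-q_2=4q_1q_3-q_2^2 .
\end{equation}
Let $X$ count the elements of $S$ in a Rayleigh triple. If we condition on the presence of a \emph{specified} element, the right side of \eqref{eq:disc} is nonpositive in every external field. If we condition on the presence of \emph{some} element, it can be positive. External fields can imitate the first kind of conditioning but not the second.

We couple many triples so that forbidding empty triples lowers the effective field on all of them. We then attach the element $\star$ through a function that responds to this change by the quantity in \eqref{eq:disc}.

The paper has four further sections. Section~\ref{sec:meanfield} computes Rayleigh differences of mean-field polynomials. Section~\ref{sec:block} contains the estimates for one triple. Section~\ref{sec:perturbation} constructs the perturbation, and Section~\ref{sec:counterexamples} proves the three theorems.

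\section{Rayleigh differences of mean-field polynomials}\label{sec:meanfield}

Let $\cP\subset\R^4$ be the simplex of probability vectors on $\{0,1,2,3\}$, with vertices $\one_0,\dots,\one_3$. Fix $\varphi\in\R^4$ and a smooth function $\Phi\colon\R\to\R$ with $\Phi''>0$. For $p\in\cP$ and $\lambda\in\R$, define the tilted law $p^\lambda$ by
\[
 p^\lambda_k=\frac{p_ke^{-\lambda\varphi_k}}{n_\lambda(p)},
 \qquad
 n_\lambda(p)=\sum_{k=0}^3p_ke^{-\lambda\varphi_k}.
\]
The mean $\varphi\cdot p^\lambda$ is nonincreasing in $\lambda$. Hence, for any $\nu_1,\dots,\nu_L\in\cP$, there is a unique $\lambda$ such that
\begin{equation}\label{eq:selfconsistent}
 \lambda=\Phi'(\varphi\cdot\bar m),
 \qquad\text{where}\qquad
 \bar m=\frac1L\sum_{j=1}^L\nu_j^\lambda .
\end{equation}
With this $\lambda$, set
\[
 \Sigma=\frac1L\sum_{j=1}^L\bigl(\diag(\nu_j^\lambda)-\nu_j^\lambda(\nu_j^\lambda)^{\mathsf T}\bigr),
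 \qquad a=\Phi''(\varphi\cdot\bar m),
 \qquad v=\varphi\cdot\Sigma\varphi,
 \qquad \gamma=\frac a{1+av}.
\]
By compactness, $\gamma\ge\gamma_0$ for a constant $\gamma_0>0$ that depends only on $\varphi$ and $\Phi$. For $d\in\R^4$ with coordinate sum zero, define the \emph{response}
\begin{equation}\label{eq:response}
 R(d)=d-\gamma\,(\varphi\cdot d)\,\Sigma\varphi .
\end{equation}
It also has coordinate sum zero, and
\begin{equation}\label{eq:response-charge}
 \varphi\cdot R(d)=\frac{\varphi\cdot d}{1+av}.
\end{equation}

For $\alpha,\beta\in\cP$, let $X_1,\dots,X_L$ be independent with laws $\alpha,\beta,\nu_3,\dots,\nu_L$. For a function $\omega$ on $\cP$, put
\[
 Z_\omega(\alpha,\beta)=\E\Bigl[\omega(m)\,e^{-L\Phi(\varphi\cdot m)}\Bigr],
 \qquad m=\frac1L\sum_{j=1}^L\one_{X_j}.
\]
Finally, let $\Omega$ be a family of smooth positive functions on $\cP$ that contains the constant $1$. Assume that $\omega$, $1/\omega$, and the first two derivatives of $\omega$ are bounded uniformly over $\omega\in\Omega$.

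The next lemma is a form of Laplace's method for sums of independent vectors (compare~\cite{Bol}). We prove it because we need uniformity in the laws.

\begin{lemma}\label{lem:meanfield}
Put $d=\alpha_1^\lambda-\alpha_0^\lambda$ and $d'=\beta_1^\lambda-\beta_0^\lambda$. As $L\to\infty$, the following hold uniformly in $\omega\in\Omega$ and in all the laws $\nu_j,\alpha,\beta,\alpha_i,\beta_i\in\cP$:
\begin{align}
 \frac{Z_\omega(\alpha,\beta)}{Z_1(\alpha,\beta)}&=\omega(\bar m)+o(1),\label{eq:mf-lln}\\
 \frac{Z_\omega(\alpha_1,\beta)}{Z_\omega(\alpha_0,\beta)}&=(1+o(1))\frac{n_\lambda(\alpha_1)}{n_\lambda(\alpha_0)},\label{eq:mf-one}\\
 \log\frac{Z_\omega(\alpha_0,\beta_0)Z_\omega(\alpha_1,\beta_1)}{Z_\omega(\alpha_1,\beta_0)Z_\omega(\alpha_0,\beta_1)}
 &=-\frac{\gamma\,(\varphi\cdot d)(\varphi\cdot d')}L+o(L^{-1}),\label{eq:mf-two}\\
 \frac{Z_\omega(\alpha_1,\beta)}{Z_1(\alpha_1,\beta)}-\frac{Z_\omega(\alpha_0,\beta)}{Z_1(\alpha_0,\beta)}
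 &=\frac{\nabla\omega(\bar m)\cdot R(d)}L+o(L^{-1}).\label{eq:mf-response}
\end{align}
\end{lemma}

\begin{proof}
\textit{Step 1: change of measure.}
Put $\bar s=\varphi\cdot\bar m$ and
\[
 B(s)=\Phi(s)-\Phi(\bar s)-\lambda(s-\bar s).
\]
By \eqref{eq:selfconsistent} and convexity, $B\ge0$, $B(\bar s)=B'(\bar s)=0$, and $B''(\bar s)=a$.

Let $Y_3,\dots,Y_L$ be independent with laws $\nu_j^\lambda$, and put $M=\sum_{j\ge3}(\one_{Y_j}-\nu_j^\lambda)$. Let $Q$ be the convex hull of the points $z_{kl}=\one_k+\one_l-\nu_1^\lambda-\nu_2^\lambda$. It is a bounded set containing $0$. For $z\in Q$ the random vector $m_z=\bar m+(M+z)/L$ lies in $\cP$. Define
\[
 H_\omega(z)=\E\Bigl[\omega(m_z)\,e^{-LB(\varphi\cdot m_z)}\Bigr].
\]
Absorbing the linear part of $\Phi$ into the laws gives
\begin{equation}\label{eq:tilt}
 Z_\omega(\alpha,\beta)=c_L\,n_\lambda(\alpha)\,n_\lambda(\beta)\sum_{k,l}\alpha_k^\lambda\beta_l^\lambda\,H_\omega(z_{kl}),
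\end{equation}
where $c_L>0$ does not depend on $\omega,\alpha,\beta$.

\textit{Step 2: Gaussian limits.}
To prove an estimate uniformly, it suffices to prove it along a subsequence of any given sequence of data with $L\to\infty$. We may therefore assume that $\bar m$, $\Sigma$, $\omega(\bar m)$ and $\nabla\omega(\bar m)$ converge, and we use the same symbols for their limits.

The summands of $M$ are independent, centered and bounded. Thus $M/\sqrt L$ has bounded moments of every order. It converges in law to a centered, possibly degenerate, Gaussian vector $\xi$ with covariance $\Sigma$. Put $u=\varphi\cdot\xi$. For any choice of $z=z_L\in Q$ we have, jointly in law,
\[
 \sqrt L(m_z-\bar m)\to\xi,\qquad LB\to\tfrac12au^2,\qquad \sqrt L\,B'\to au,\qquad B''\to a,
\]
where $B,B',B''$ are evaluated at $\varphi\cdot m_z$. Since $e^{-LB}\le1$, each integrand below, suitably rescaled, is bounded by a polynomial in $|M|/\sqrt L$. Expectations therefore converge.

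With $h=\E e^{-au^2/2}=(1+av)^{-1/2}$, the Gaussian integrals we need are
\[
 \E\bigl[u\,e^{-au^2/2}\bigr]=0,\qquad
 \E\bigl[(a^2u^2-a)e^{-au^2/2}\bigr]=-h\gamma,\qquad
 \E\bigl[\xi\,au\,e^{-au^2/2}\bigr]=h\gamma\,\Sigma\varphi .
\]
Let $w$ be a bounded vector with coordinate sum zero, and let $D_w$ be the derivative in the direction $w$. Uniformly for $z\in Q$,
\begin{align}
 H_\omega(z)&=h\,\omega(\bar m)+o(1),\label{eq:H0}\\
 D_wH_\omega(z)&=\E\Bigl[\Bigl(\frac{D_w\omega}L-(\varphi\cdot w)\,\omega B'\Bigr)e^{-LB}\Bigr]=o(L^{-1/2}),\label{eq:H1}\\
 D_w^2H_\omega(z)&=(\varphi\cdot w)^2\,\E\Bigl[\omega\Bigl(B'^2-\frac{B''}L\Bigr)e^{-LB}\Bigr]+O(L^{-3/2})\notag\\
 &=-\frac{h\gamma\,\omega(\bar m)(\varphi\cdot w)^2}L+o(L^{-1}).\label{eq:H2}
\end{align}
Equations \eqref{eq:tilt} and \eqref{eq:H0} give \eqref{eq:mf-lln} and \eqref{eq:mf-one}.

\textit{Step 3: proof of \eqref{eq:mf-two}.}
By \eqref{eq:H0}--\eqref{eq:H2} and Taylor's formula,
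\[
 H_\omega(z)=H_\omega(0)\Bigl(1+\ell(z)-\frac{\gamma(\varphi\cdot z)^2}{2L}+o(L^{-1})\Bigr),
\]
where $\ell$ is linear and has norm $o(L^{-1/2})$. Insert this in \eqref{eq:tilt} and take logarithms. The square of the linear term is $o(L^{-1})$. In the alternating sum on the left of \eqref{eq:mf-two}, all terms that depend on only one of the two laws cancel. The only remaining term comes from $-\gamma\varphi_k\varphi_l/L$, and it equals $-\gamma(\varphi\cdot d)(\varphi\cdot d')/L$.

\textit{Step 4: proof of \eqref{eq:mf-response}.}
Put $\tilde\omega=\omega-\omega(\bar m)$. Then $H_{\tilde\omega}(0)=O(L^{-1/2})$. The first equality in \eqref{eq:H1} and the third Gaussian integral give
\[
 D_wH_{\tilde\omega}(z)=\frac hL\,\nabla\omega(\bar m)\cdot R(w)+o(L^{-1}).
\]
Moreover, $H_1(z)=H_1(0)(1+o(L^{-1/2}))$ and $H_1(0)\to h$. By \eqref{eq:tilt},
\[
 \frac{Z_\omega(\alpha,\beta)}{Z_1(\alpha,\beta)}
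 =\omega(\bar m)+\frac{H_{\tilde\omega}(0)}{H_1(0)}
 +\frac{\nabla\omega(\bar m)\cdot R(\alpha^\lambda+\beta^\lambda-\nu_1^\lambda-\nu_2^\lambda)}L+o(L^{-1}).
\]
Subtract the cases $\alpha=\alpha_1$ and $\alpha=\alpha_0$.
\end{proof}

\section{A block of three variables}\label{sec:block}

Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric polynomials in three variables. For $0<c\le1/2$ and $x\in\R_{>0}^3$, define
\[
 P_c(x)=c+\sigma_1(x)+\sigma_2(x)+\tfrac9{10}\sigma_3(x),
 \qquad
 p(c,x)=\frac{\bigl(c,\sigma_1,\sigma_2,\tfrac9{10}\sigma_3\bigr)}{P_c(x)}\in\cP .
\]
Thus $p(c,x)$ is the law of the size $X$ of a random subset of a triple, chosen according to $P_c$ in the field $x$. For $i\in\{0,1\}$, let $\alpha_i(c,x)$ be the law of $X$ given that the indicator of the first element equals $i$. For $p\in\cP$, write
\[
 N(p)=p_1+2p_2+3p_3 .
\]
We set $K=10^9$.

\begin{lemma}\label{lem:block}
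Let $0<c\le1/2$ and $x\in\R_{>0}^3$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $z\ge0$, we have $(c+z)(1+\tfrac9{10}z)\le\tfrac9{10}(1+z)^2$.
\item Put $d=\alpha_1(c,x)-\alpha_0(c,x)$ and $D_j=\sum_{k\ge j}d_k$. Then $D_1,D_2,D_3\ge0$, and
\[
 N(d)=D_1+D_2+D_3\ge c/2 .
\]
\item The law $p=p(c,x)$ satisfies
\[
 \Var_pX\le p_2+\frac1{200}+\Bigl(\frac Kc+9\Bigr)p_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by comparing coefficients.

For (ii), put $b=9/10$, $s=x_2+x_3$ and $r=x_2x_3\le s^2/4$. The laws $\alpha_0$ and $\alpha_1$ are proportional to $(c,s,r,0)$ and $(0,1,s,br)$. Hence
\[
 D_1=\frac c{c+s+r},\qquad D_3=\frac{br}{1+s+br},
\]
and
\[
 D_2\ge\frac s{s+r}-\frac1{1+s+br}
 =\frac{s^2-r+bsr}{(s+r)(1+s+br)}
 \ge\frac34\cdot\frac s{1+s+br}.
\]
It follows that $N(d)\ge D_1+\frac34\,s/(1+s)$. If $s\ge c$, the second term is at least $c/2$. If $s<c$, then $r\le c$ and $D_1\ge1/3\ge c/2$.

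For (iii), let $q$ be the law $p$ conditioned on $X\ge1$, and put $\mathcal D=4q_1q_3-q_2^2$. By the law of total variance and \eqref{eq:disc},
\[
 \Var_pX\le(1-p_0)\Var_qX+9p_0=p_2+(1-p_0)\mathcal D+9p_0 .
\]
It is enough to show that $\mathcal D\le 1/200+Kp_0/c$. Assume $x_1\ge x_2\ge x_3$. Then
\[
 4\sigma_1\sigma_3-\sigma_2^2
 =-x_1^2(x_2-x_3)^2+2x_1x_2x_3(x_2+x_3)-x_2^2x_3^2
 \le4x_1x_2^2x_3 .
\]
The normalizing constant $\sigma_1+\sigma_2+b\sigma_3$ of $q$ is at least $x_1x_2$, and also at least $bx_1x_2x_3$. Therefore $\mathcal D\le4/(bx_1)$. If $x_1\ge900$, this is less than $1/200$. If $x_1<900$, then $P_c(x)\le901^3<K$, and so
\[
 \mathcal D\le1\le K/P_c(x)=Kp_0/c .\qedhere
\]
\end{proof}

The term containing $p_0$ in (iii) cannot be omitted. Indeed, $p(c,(1,1,1))$ conditioned on $X\ge1$ is
\begin{equation}\label{eq:q}
 q=\tfrac1{23}(0,10,10,3),
\end{equation}
and for this law
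\begin{equation}\label{eq:gap}
 N(q)=\frac{39}{23},
 \qquad
 \Var_qX-q_2=\frac{20}{529}>\frac1{100}+\frac1{40}.
\end{equation}
From now on $q$ denotes the law \eqref{eq:q}.

\section{The perturbation}\label{sec:perturbation}

Put $T=80K$. Fix a smooth function $\tau\colon\R\to(-1,T+1)$ with $\tau'>0$ and
\begin{equation}\label{eq:tau}
 \tau\bigl(N(q)-1/T\bigr)=0,\qquad \tau\bigl(N(q)\bigr)=T ;
\end{equation}
a rescaled logistic function will do. Define
\[
 g(t)=-4(T+1-t)-KTe^{-t},
 \qquad
 \Gamma=\max_{-1\le t\le T+1}\bigl(|g(t)|+|t|\bigr).
\]
On $[-1,T+1]$ we have $g<0$ and $g'(t)=4+KTe^{-t}$. None of these choices involves the small parameter $\eps>0$, which we now introduce. Set
\[
 b_0=\frac{69}{10}\cdot\frac\eps T,
 \qquad
 \varphi=\Bigl(-\frac1\eps,\,1,\,2,\,3\Bigr),
 \qquad
 \Phi(s)=\eps\int_0^s\tau(r)\,dr .
\]
We always assume that
\begin{equation}\label{eq:eps}
 \eps\le\frac1{1800\,\Gamma}
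 \qquad\text{and}\qquad
 b_0e^{T+1}\le\frac12 .
\end{equation}
For $m\in\cP$, put $t(m)=\tau(\varphi\cdot m)$. The perturbation is the smooth function
\begin{equation}\label{eq:Psi}
 \Psi(m)=N(m)+\eps\,t(m)\Bigl(m_2+\frac1{100}\Bigr)+g\bigl(t(m)\bigr)\,m_0 .
\end{equation}

Equation \eqref{eq:selfconsistent} now reads $\lambda=\eps t$, where $t=t(\bar m)\in(-1,T+1)$. Tilting by this $\lambda$ preserves the family of laws in Section~\ref{sec:block}:
\begin{equation}\label{eq:tilted-block}
 p(b_0,x)^\lambda=p(c,e^{-\lambda}x),
 \qquad
 \alpha_i(b_0,x)^\lambda=\alpha_i(c,e^{-\lambda}x),
 \qquad c=b_0e^t .
\end{equation}
By \eqref{eq:eps}, we have $b_0e^{-1}\le c\le1/2$. Put $c_0=b_0e^{-1}/2$.

The first proposition says that adding one element raises $\Psi$, in every external field.

\begin{prop}\label{prop:monotone}
Let $\nu_j=p(b_0,x^{(j)})$ for $1\le j\le L$, with arbitrary $x^{(j)}\in\R_{>0}^3$, and let $\lambda,\bar m,R$ be as in Section~\ref{sec:meanfield}. For any $x\in\R_{>0}^3$, the vector $d=\alpha_1(b_0,x)^\lambda-\alpha_0(b_0,x)^\lambda$ satisfies
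\[
 \varphi\cdot d\ge c_0
 \qquad\text{and}\qquad
 \nabla\Psi(\bar m)\cdot R(d)\ge c_0/2 .
\]
\end{prop}

\begin{proof}
By \eqref{eq:tilted-block} and Lemma~\ref{lem:block}(ii),
\[
 \varphi\cdot d=N(d)+D_1/\eps\ge N(d)\ge c_0 .
\]
Write $w=R(d)$, $t=t(\bar m)$, $g=g(t)$, $g'=g'(t)$, and $\theta=\gamma(\varphi\cdot d)/\eps>0$.

\textit{Step 1: the derivative of $\Psi$.}
Since $a=\eps\tau'(\varphi\cdot\bar m)$, equation \eqref{eq:response-charge} shows that the derivative of $t(\cdot)$ at $\bar m$ in the direction $w$ equals $\theta$. Thus
\[
 \nabla\Psi(\bar m)\cdot w
 =N(w)+\eps tw_2+gw_0+\theta\Bigl[\eps\Bigl(\bar m_2+\frac1{100}\Bigr)+g'\bar m_0\Bigr].
\]
Equation \eqref{eq:response-charge} also gives $N(w)-w_0/\eps=\varphi\cdot w>0$. As $g<0$, it follows that $gw_0\ge\eps gN(w)$. Define $F\in\R^4$ by
\[
 F_k=(1+\eps g)k+\eps t\,1_{\{k=2\}} .
\]
Then
\begin{equation}\label{eq:step1}
 \nabla\Psi(\bar m)\cdot w\ge F\cdot w+\theta\Bigl[\eps\Bigl(\bar m_2+\frac1{100}\Bigr)+g'\bar m_0\Bigr].
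\end{equation}
By \eqref{eq:eps}, $|F_k-k|\le3\eps\Gamma\le1/600$. Also $F_0=0$ and $F_k\le3$ for all $k$.

\textit{Step 2: the direct effect.}
Every increment $F_j-F_{j-1}$ is at least $1/2$. Lemma~\ref{lem:block}(ii) therefore gives
\begin{equation}\label{eq:step2}
 F\cdot d=\sum_{j=1}^3(F_j-F_{j-1})D_j\ge\frac{N(d)}2\ge\frac{c_0}2 .
\end{equation}

\textit{Step 3: the reaction of the other blocks.}
We have $\varphi_X=X-\eps^{-1}1_{\{X=0\}}$. For each of the laws $p=\nu_j^\lambda$,
\[
 \eps\Cov_p(F_X,\varphi_X)=\eps\Cov_p(F_X,X)+p_0\,\E_pF_X
 \le\eps\Bigl(\Var_pX+\frac1{200}\Bigr)+3p_0 ,
\]
because $|\Cov_p(F_X-X,X)|\le3/600$. Now apply Lemma~\ref{lem:block}(iii) with $c=b_0e^t$. Since $\eps K/c\le KTe^{-t}$ and $9\eps\le1$, we obtain
\[
 \eps\Cov_p(F_X,\varphi_X)
 \le\eps\Bigl(p_2+\frac1{100}\Bigr)+\bigl(KTe^{-t}+4\bigr)p_0
 =\eps\Bigl(p_2+\frac1{100}\Bigr)+g'p_0 .
\]
Averaging over $j$ gives
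\[
 \eps\,F\cdot\Sigma\varphi\le\eps\Bigl(\bar m_2+\frac1{100}\Bigr)+g'\bar m_0 .
\]
By \eqref{eq:response}, $F\cdot w=F\cdot d-\theta\eps\,F\cdot\Sigma\varphi$. So the right side of \eqref{eq:step1} is at least $F\cdot d$, and \eqref{eq:step2} finishes the proof.
\end{proof}

The second proposition says that forbidding empty triples nevertheless lowers $\Psi$. Let $m^\circ$ be the point $\bar m$ obtained when every $\nu_j$ equals $p(b_0,(1,1,1))$. Let $m^+$ be the point obtained when every $\nu_j$ equals $q$. Neither point depends on $L$.

\begin{prop}\label{prop:gap}
For all sufficiently small $\eps>0$, we have $\Psi(m^+)<\Psi(m^\circ)$.
\end{prop}

\begin{proof}
We let $\eps\to0$, keeping $T,\tau,g$ fixed. In both cases $\lambda=\eps t=O(\eps)$. Since $q_0=0$, the law $q^\lambda$ is proportional to $(q_ke^{-\lambda k})_k$. Hence $q^\lambda=q+O(\eps)$ and
\begin{equation}\label{eq:mean-expansion}
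 N(q^\lambda)=N(q)-\lambda\Var_qX+O(\eps^2).
\end{equation}

First consider $m^+=q^\lambda$. Here $\varphi\cdot m^+\to N(q)$, so $t(m^+)\to T$ by \eqref{eq:tau}. By \eqref{eq:Psi} and \eqref{eq:mean-expansion},
\[
 \Psi(m^+)=N(q)-\eps T\Bigl(\Var_qX-q_2-\frac1{100}\Bigr)+o(\eps).
\]

Next consider $m^\circ$, and put $t=t(m^\circ)$. We have $m^\circ=m_0^\circ\one_0+(1-m_0^\circ)q^\lambda$, where
\[
 m_0^\circ=\frac{b_0e^t}{69/10+O(\eps)}=\frac{\eps e^t}T\bigl(1+O(\eps)\bigr).
\]
Therefore $t=\tau\bigl(N(q)-e^t/T+O(\eps)\bigr)$. The function $t\mapsto t-\tau(N(q)-e^t/T)$ is strictly increasing, and it vanishes at $0$ by \eqref{eq:tau}. Hence $t\to0$ and $\lambda=o(\eps)$. This gives
\[
 \Psi(m^\circ)=N(q)+\frac\eps T\bigl(g(0)-N(q)\bigr)+o(\eps).
\]

The leading terms cancel. By \eqref{eq:gap} and the choice $T=80K$,
\[
 \lim_{\eps\to0}\frac{\Psi(m^+)-\Psi(m^\circ)}\eps
 \le-\frac T{40}+\frac{N(q)+4(T+1)}T+K
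 \le-K+5<0 .\qedhere
\]
\end{proof}

\section{Counterexamples to negative association}\label{sec:counterexamples}

\subsection{A Rayleigh measure that is not negatively associated}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eta<1/2$. Fix $\eps$ satisfying \eqref{eq:eps} and Proposition~\ref{prop:gap}, and put $\Delta=\Psi(m^\circ)-\Psi(m^+)>0$. Choose $\Lambda>0$ with $e^{\Lambda\Delta/2}>1/\eta$, and define
\[
 \omega_\star(m)=\exp\Bigl(\Lambda\Bigl[\frac{\Psi(m^\circ)+\Psi(m^+)}2-\Psi(m)\Bigr]\Bigr),
 \qquad
 \Omega=\{1-r+r\omega_\star:0\le r\le1\}.
\]
This family satisfies the hypotheses of Lemma~\ref{lem:meanfield}. All parameters except $L$ are now fixed.

Let $E$ consist of $\star$ and $L$ disjoint triples $B_1,\dots,B_L$. For $S\subset E\setminus\{\star\}$, put
\[
 X_j(S)=|S\cap B_j|,\qquad m(S)=\frac1L\sum_{j=1}^L\one_{X_j(S)} .
\]
With $b_1=b_2=1$ and $b_3=9/10$, define
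\begin{equation}\label{eq:f}
 f(x)=\sum_{S\subset E\setminus\{\star\}}
 \Bigl(\prod_{j=1}^Lb_{X_j(S)}\Bigr)\,
 e^{-L\Phi(\varphi\cdot m(S))}\,
 \bigl(1+x_\star\,\omega_\star(m(S))\bigr)\,x^S .
\end{equation}
All coefficients of $f$ are positive. Let $\mu$ be the measure with generating polynomial $f/f(1,\dots,1)$.

We first show that $f$ is Rayleigh for large $L$. Given distinct $i,i'\in E$, write
\[
 f=f_{00}+x_if_{10}+x_{i'}f_{01}+x_ix_{i'}f_{11},
\]
where the $f_{kl}$ do not involve $x_i$ or $x_{i'}$. Then \eqref{eq:rayleigh} for this pair is the inequality $f_{00}f_{11}\le f_{10}f_{01}$.

Fix $x\in\R_{>0}^E$, and let $x^{(j)}$ be its restriction to $B_j$. We apply Lemma~\ref{lem:meanfield} with
\[
 \nu_j=p(b_0,x^{(j)}),\qquad \omega=\frac{1+x_\star\omega_\star}{1+x_\star}\in\Omega .
\]
All error terms below are uniform in $x$. By symmetry there are three kinds of pairs.

\textit{Step 1: $i$ and $i'$ are the first elements of $B_1$ and $B_2$.}
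Put $\alpha_k=\alpha_k(b_0,x^{(1)})$ and $\beta_l=\alpha_l(b_0,x^{(2)})$. Then $f_{kl}$ equals $Z_\omega(\alpha_k,\beta_l)$ times a positive factor depending only on $k$ and a positive factor depending only on $l$. By \eqref{eq:mf-two} and Proposition~\ref{prop:monotone},
\[
 \log\frac{f_{00}f_{11}}{f_{10}f_{01}}\le-\frac{\gamma_0c_0^2}L+o(L^{-1}).
\]

\textit{Step 2: $i$ and $i'$ both lie in $B_1$.}
Let $y$ be the field at the third element of $B_1$. Let $\alpha_{kl}$ be the law of the size of the first block, under $P_{b_0}$, given that the indicators of $i$ and $i'$ are $k$ and $l$. Up to a common positive factor,
\[
 f_{kl}=(b_{k+l}+yb_{k+l+1})\,Z_\omega(\alpha_{kl},\nu_2).
\]
Put $c=b_0e^{t(\bar m)}\le1/2$ and $z=ye^{-\lambda}$. The numbers $(b_{k+l}+yb_{k+l+1})\,n_\lambda(\alpha_{kl})$ for $k+l=0,1,2$ are
\[
 c+z,\qquad e^{-\lambda}(1+z),\qquad e^{-2\lambda}\bigl(1+\tfrac9{10}z\bigr).
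\]
By \eqref{eq:mf-one} and Lemma~\ref{lem:block}(i),
\[
 \frac{f_{00}f_{11}}{f_{10}f_{01}}
 =(1+o(1))\frac{(c+z)(1+\frac9{10}z)}{(1+z)^2}\le\frac9{10}+o(1).
\]

\textit{Step 3: $i$ is the first element of $B_1$ and $i'=\star$.}
With $\alpha_k$ as in Step~1, we have $f_{k1}/f_{k0}=Z_{\omega_\star}(\alpha_k,\nu_2)/Z_1(\alpha_k,\nu_2)$. Since $\nabla\omega_\star=-\Lambda\omega_\star\nabla\Psi$, equation \eqref{eq:mf-response} and Proposition~\ref{prop:monotone} give
\[
 \frac{f_{11}}{f_{10}}-\frac{f_{01}}{f_{00}}
 \le-\frac{\Lambda c_0\min_\cP\omega_\star}{2L}+o(L^{-1}).
\]

These three estimates are uniform in $x$. Hence $f$ is Rayleigh for every sufficiently large $L$.

\textit{Step 4: the increasing event.}
Let
\[
 \cA=\{S\subset E: S\cap B_j\ne\varnothing\text{ for every }j\}.
\]
This event is increasing and does not depend on $\star$. The odds $\mu(\star\in S)/\mu(\star\notin S)$ equal $Z_{\omega_\star}/Z_1$, computed with all $L$ laws equal to $p(b_0,(1,1,1))$. Restricting \eqref{eq:f} to $\cA$ replaces each of these laws by $q$. By \eqref{eq:mf-lln}, as $L\to\infty$,
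\begin{align*}
 \frac{\mu(\star\in S)}{\mu(\star\notin S)}&\longrightarrow\omega_\star(m^\circ)=e^{-\Lambda\Delta/2}<\eta,\\
 \frac{\mu(\star\in S\mid\cA)}{\mu(\star\notin S\mid\cA)}&\longrightarrow\omega_\star(m^+)=e^{\Lambda\Delta/2}>\frac1\eta .
\end{align*}
Every sufficiently large $L$ therefore gives the required measure.
\end{proof}

\subsection{Failure of negative regression}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
Take $\mu$ from Theorem~\ref{thm:main} with $\eta=1/2$. It is Rayleigh, so it satisfies h-NLC$+$ and, in particular, h-NLC. The increasing events $\cA$ and $\{\star\in S\}$ depend on disjoint sets of elements and have strictly positive covariance. Thus $\mu$ is not negatively associated. Positive covariance also means that
\[
 \mu(\cA\mid\star\in S)>\mu(\cA\mid\star\notin S),
\]
so $\mu$ is not JNRD.
\end{proof}

\subsection{Failure of the Feder--Mihail property}

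\begin{proof}[Proof of Theorem~\ref{thm:FM}]
We run the induction of~\cite{FM} on a smallest counterexample. Consider Rayleigh measures $\mu$ of full support, together with an element $\star$ and an increasing event $\cA$ not depending on $\star$, such that $\mu_1(\cA)>\mu_0(\cA)$. Here $\mu_k$ is the law of the other elements given that the indicator of $\star$ equals $k$. Such data exist by Theorem~\ref{thm:main}. Choose them with $|E|$ as small as possible. Since $\cA$ is nontrivial, $|E|\ge2$.

Conditioning on the state of an element preserves full support. It also preserves the Rayleigh property, as one sees by letting the corresponding variable tend to $0$ or $\infty$ in \eqref{eq:rayleigh}. For $i\ne\star$, let $I$ be the indicator of $i$. Then
\begin{align*}
 0<\mu_1(\cA)-\mu_0(\cA)
 ={}&\sum_{k=0}^1\mu_0(I=k)\bigl[\mu_1(\cA\mid I=k)-\mu_0(\cA\mid I=k)\bigr]\\
 &+\bigl[\mu_1(I=1)-\mu_0(I=1)\bigr]\bigl[\mu_1(\cA\mid I=1)-\mu_1(\cA\mid I=0)\bigr].
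\end{align*}
The sum is nonpositive by minimality. The first factor on the last line is nonpositive because $\mu$ is Rayleigh. Hence the second factor is strictly negative. This holds for every $i\ne\star$, so $\mu_1$ and $\cA$ have the required property.
\end{proof}

\begin{remark}
The ground sets in our examples are very large, and we have not tried to optimize the constants. We do not determine the size of the smallest counterexample. We also do not decide the one implication left in Conjecture~\ref{conj:hierarchy}, namely whether JNRD implies CNA, with or without external fields.
\end{remark}

\end{document}
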